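# A Point Process Framework for Simulating Lossy Boson Sampling in Every Interferometer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Photon loss makes boson sampling easier to simulate. For arbitrary interferometers with ideal detectors, however, existing guarantees stop when about $\sqrt n$ of the $n$ input photons survive. We give a classical sampler that works for every linear-optical network when up to $cn/\log^2 n$ photons survive. It runs in quasi-polynomial time and has inverse-polynomial error in total variation. The loss may be nonuniform, and each source may emit any entangled state of a fixed, bounded number of photons. We treat the detected photons as a thinned point process and prove that the posterior intensity of the lost photons is exponentially close to a low-degree polynomial in the observed counts. This follows from a variance inequality for Palm distributions of small order, which we establish for all networks. The sampler computes these polynomials from low-order moments and generates the photons one at a time.

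## 1 Introduction

A boson sampler sends $n$ photons through a linear-optical network and counts the photons in each output mode. Sampling these counts is believed to be hard for classical computers [1]. In a real device, each photon reaches the detectors with some probability $\eta$, which decreases exponentially with the depth of the network. The evidence for hardness persists when a constant number of photons is lost [2]. A basic question, posed in this form by Oszmaniec and Brod [20], is how much loss a device can sustain before it becomes classically simulable.

For arbitrary networks, the known answer has been a square-root law. When $\eta n=o(\sqrt n)$, the lossy input can be replaced by a particle-separable or thermal state [20, 13], and this extends to nonuniform loss [6]. Matrix product states approach the same scale [21]. Both methods provably fail beyond it.

Results that go further restrict the experiment. The noise sensitivity arguments of [15, 23] concern Haar-random interferometers, for which Go and Jeong [14] and Lim [16] recently obtained polynomial-time samplers at every constant loss rate. Angrisani and Mhiri [5] treat thermal loss for interferometers that are Haar-random or satisfy a flatness condition. Other methods need sparse circuits [19] or dark counts [22], and [17] passes the square-root scale for Gaussian inputs. These works leave open whether a carefully designed network can remain exponentially hard with, say, $n^{0.9}$ surviving single photons.

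We show that no such network exists. Every network of transmission $\eta\le c/\log^2 n$ can be simulated in time $n^{O(\log n)}$. This permits $cn/\log^2 n$ survivors, which is within a factor $O(\log^2 n)$ of the total number of photons. We do not settle the case of constant $\eta$.

Our sampler adds photons one at a time, as in [9]. Each new photon is drawn from a posterior mean, as in sampling by localization [8, 12]. The main task is to approximate this posterior mean. It is a ratio of probabilities, and in a worst-case network destructive interference can make the denominator arbitrarily small. We avoid estimating denominators by working throughout in $L^2$ of the true output law.

The paper makes three contributions.

1. Theorem 3.1 shows that posterior means given a thinned point process are exponentially close to low-degree polynomials, under a condition on Palm distributions of small order.
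2. Proposition 3.1 verifies this condition for independent photon sources and every network.
3. Algorithm 1 and Theorem 4.2 give the resulting classical simulation.

Section 2 reviews lossy optics and thinning. Subsection 3.1 states the approximation theorem, and Subsection 3.2 verifies its hypothesis for photons. Section 4 presents the sampler, which Subsection 4.1 applies to lossy networks. Section 5 discusses what remains open, and the appendix proves Theorem 3.1.

## 2 Background

Subsection 2.1 defines the sampling problem, and Subsection 2.2 collects the probabilistic tools. Throughout, $\mathbb N$ includes $0$ and $e_y$ is the $y$th unit vector. For $x,\alpha\in\mathbb N^m$ we write $|\alpha|=\sum_y\alpha_y$, $\alpha!=\prod_y\alpha_y!$ and $\binom{x}{\alpha}=\prod_y\binom{x_y}{\alpha_y}$.

### 2.1 Lossy Linear Optics

**Definition 2.1.** A *source* is a finite set of modes together with a unit vector $\psi_i$ in their Fock space that has exactly $r_i$ photons. An *input of order $r\ge1$* is a product $\psi=\bigotimes_i\psi_i$ of sources on disjoint sets of modes, with all $r_i\le r$. We write $n=\sum_i r_i\ge 1$, and $N$ for the total number of input modes.

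Standard boson sampling has $r=1$. Fock states, Bell pairs and dual-rail GHZ states are other examples of sources.

**Definition 2.2.** A *network* is a complex $m\times N$ matrix $A$ with operator norm $\|A\|\le1$. It has *transmission at most $\eta$* if $\|A\|^2\le\eta$. Complete $A$ to a unitary matrix, feed vacuum into the additional inputs, and count photons in the $m$ outputs corresponding to the rows of $A$. The law of these counts is the *output law* $\mu_A$.

Uniform loss corresponds to $A=\sqrt\eta\,U$ with $U$ an isometry. Let $\hat a_k$ and $\hat c_y$ be the input and output annihilation operators. If $X\sim\mu_A$, then

$$
\mathbb E\binom X\alpha=\frac{\|\hat c^{\,\alpha}\psi\|^2}{\alpha!}=\frac1{\alpha!}\Big\|\prod_{y=1}^m\Big(\sum_{k=1}^N A_{yk}\hat a_k\Big)^{\alpha_y}\psi\Big\|^2. \tag{1}
$$

Since $|X|\le n$, these moments determine $\mu_A$.

For computational statements, the entries of $A$ lie in $\mathbb Q[\mathrm i]$. Each $\psi_i$ is given, up to normalization, as a polynomial in creation operators over $\mathbb Q[\mathrm i]$ applied to the vacuum, with its monomials listed. We write $L\ge m+N+n$ for a bound on the bit length of these data and of the rational parameters $\eta$ and $\varepsilon$.

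### 2.2 Point Processes and Thinning

A finite point process on $\{1,\dots,m\}$ is a random vector $Y\in\mathbb N^m$, regarded as a multiset of points. All processes below have a bounded number of points. See [10] for the general theory.

**Definition 2.3.** The *$t$-thinning* $X_t$ of $Y$ retains each point independently with probability $t$. For $f:\mathbb N^m\to\mathbb R$, let $K_tf(z)$ be the expectation of $f$ at a $t$-thinning of the fixed multiset $z$.

**Definition 2.4.** The *binomial moments* of $Y$ are $\rho(\alpha)=\mathbb E\binom Y\alpha$. When $\rho(\alpha)>0$, the *reduced Palm distribution* at $\alpha$ is defined by

$$
\mathbb E_\alpha\, g(Y)=\rho(\alpha)^{-1}\,\mathbb E\Big[\binom Y\alpha g(Y-\alpha)\Big].
$$

We write $\operatorname{Var}_\alpha$ for variance under this distribution.

Thinning acts on moments by $\mathbb E\binom{X_t}\alpha=t^{|\alpha|}\rho(\alpha)$. By (1), if $\|A\|^2\le\eta$, then $\mu_A$ is the $\eta$-thinning of $\mu_{A/\sqrt\eta}$.

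Let $\mathcal P_k$ be the space of real polynomials on $\mathbb N^m$ of degree at most $k$. It is spanned by the functions $\binom x\alpha$ with $|\alpha|\le k$. Put $D_yf(x)=f(x+e_y)-f(x)$ and $D^\alpha=\prod_yD_y^{\alpha_y}$. The definitions give

$$
K_sK_t=K_{st},\qquad D^\alpha K_t=t^{|\alpha|}K_tD^\alpha. \tag{2}
$$

**Definition 2.5.** For $0<t<1$ and $l\ge0$, the *level-$l$ form* is

$$
\langle f,g\rangle_l=\big(t(1-t)\big)^l\sum_{|\alpha|=l}\mathbb E\Big[\binom Y\alpha\,(K_tD^\alpha f)(Y-\alpha)\,(K_tD^\alpha g)(Y-\alpha)\Big].
$$

The *level-$l$ weight* of $f$ is $W_l(f)=\langle f,f\rangle_l$.

**Theorem 2.1 (Parseval's Identity).** *For all $f$ and $g$, we have $\mathbb E[f(X_t)g(X_t)]=\sum_{l\ge0}\langle f,g\rangle_l$. In particular, $W_0(f)=\mathbb E[(K_tf(Y))^2]$ and $\sum_{l\ge1}W_l(f)=\mathbb E\operatorname{Var}(f(X_t)\mid Y)$.*

*Proof.* This is the biased Fourier expansion [18, Chapter 8]. Fix $Y$, label its points, and let $\zeta_i$ indicate that point $i$ is retained. The products $\prod_{i\in S}(\zeta_i-t)/\sqrt{t(1-t)}$ form an orthonormal basis. If $S$ has counts $\alpha$, the corresponding coefficient of $f(X_t)$ is $(t(1-t))^{|\alpha|/2}(K_tD^\alpha f)(Y-\alpha)$. There are $\binom Y\alpha$ such sets. Averaging over $Y$ finishes the proof. ∎

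## 3 Posterior Intensities

We first state an approximation theorem for general point processes. We then show that photon counts satisfy its hypothesis and give an example.

### 3.1 Model

We regard the law of $Y$ as a prior and $X_t$ as an incomplete observation. The *posterior intensity* of the unobserved points is

$$
\lambda_t(y\mid x)=\mathbb E[\,Y_y\mid X_t=x\,]-x_y\in[0,n].
$$

Table 1 gives the optical meaning of these objects.

**TABLE 1.** *Point process objects and their optical counterparts.*

| Point process | Linear optics |
|---|---|
| Prior process $Y$ | Counts of the network $A/\sqrt\eta$ |
| Observation $X_\eta$ | Counts of the network $A$ |
| Palm distribution at $\alpha$ | Counts of the photon-subtracted state $\hat c^{\,\alpha}\psi$ |
| Posterior intensity | Expected counts of the photons removed by thinning, given the detections |

Fix an integer $d\ge1$ and $s\in(0,1)$, and consider the following assumptions.

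**(M1)** $Y$ takes values in $\mathbb N^m$, and $|Y|\le n$.

**(M2)** For every $\alpha$ with $|\alpha|\le d$ and $\rho(\alpha)>0$, and every $\varphi:\mathbb N^m\to\mathbb R$,

$$
\operatorname{Var}_\alpha\big(K_s\varphi(Y)\big)\le\tfrac12\operatorname{Var}_\alpha\big(\varphi(X_s)\big).
$$

Assumption (M2) is a spectral gap for the chain that thins a configuration and then resamples it from the posterior. Such gaps are familiar from high-dimensional expanders [4], and related hypotheses yield low-degree decompositions and approximations [11, 7]. For our application it matters that (M2) conditions on at most $d$ points, even though $X_t$ may contain far more.

**Theorem 3.1 (Low-Degree Approximation of Posterior Means).** *Suppose (M1) and (M2) hold. For every $t\in[0,1)$ and every $G:\mathbb N^m\to\mathbb R$,*

$$
\min_{q\in\mathcal P_d}\mathbb E\Big[\big(\mathbb E[G(Y)\mid X_t]-q(X_t)\big)^2\Big]\le\Big(\frac{4(d+1)t}{s}\Big)^{d+1}\operatorname{Var}G(Y). \tag{3}
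$$

The proof is in Appendix A. The factor multiplying the variance in (3) does not depend on $m$ or $n$, and no lower bound on any probability is required.

### 3.2 A Family of Admissible Priors: Independent Photon Sources

We now specialize (M1) as follows.

**(M1′)** $Y$ has the output law of an arbitrary network whose input has order $r$.

**Proposition 3.1.** *Under (M1′), assumption (M2) holds for every $d\ge1$ with $s=1/(200rd)$.*

We first fix notation. Complete the network to a unitary, and regard the additional vacuum inputs as one more source, with no photons. Let $\mathcal F$ be the Fock space of all modes, and let $\hat N$ be the vector of number operators of the $m$ monitored outputs.

Thinning is implemented by the beam splitter isometry $B:\mathcal F\to\mathcal F\otimes\mathcal F$. It substitutes $\sqrt s\,\hat a^\dagger\otimes1+\sqrt{1-s}\,1\otimes\hat a^\dagger$ for every creation operator $\hat a^\dagger$. We call the second factor the *environment*. The map $B$ has the same form in every orthonormal basis of modes, and it factors over the sources as $B=\bigotimes_iB_i$. For a $k$-photon vector $u$,

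$$
Bu=\sum_{|\beta|\le k}\frac{s^{|\beta|/2}(1-s)^{(k-|\beta|)/2}}{\sqrt{\beta!}}\;|\beta\rangle\otimes\hat a^\beta u. \tag{4}
$$

In particular, the number of photons in the first factor is binomial with parameters $k$ and $s$. Writing (4) in the output basis gives

$$
B^\dagger\big(\varphi(\hat N)\otimes1\big)B=(K_s\varphi)(\hat N). \tag{5}
$$

For a unit vector $\chi$, let $p_\chi$ be the law of $\hat N\otimes1$ in the state $B\chi$.

Let $\mathcal D_i$ be the space of states of the modes of source $i$ with fewer than $r_i$ photons. Put $\mathcal H_i=\mathbb C\psi_i\oplus\mathcal D_i$. This space is invariant under annihilation operators. Let $P_i$ be the projection onto $\mathcal H_i$, let $P=\bigotimes_iP_i$, and let $\mathcal M_j$ be the subspace of $\bigotimes_i\mathcal H_i$ with exactly $n-j$ photons.

The proof of Proposition 3.1 uses the following fact: after thinning, all states in $\mathcal M_j$ look alike, however the missing photons are superposed.

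**Lemma 3.1.** *Let $s=1/(200rd)$ and $j\le d$. Every unit vector $\chi\in\mathcal M_j$ satisfies $d_{\rm TV}(p_\chi,p_\psi)\le1/10$.*

*Proof.* Choose an orthonormal basis of each $\mathcal H_i$ consisting of $\psi_i$ and vectors of definite photon number in $\mathcal D_i$. The product basis vectors with $n-j$ photons form a basis of $\mathcal M_j$. Each of them has at most $j$ factors in the spaces $\mathcal D_i$.

*Step 1: silencing the deficient sources.* Define $B_i'$ on $\mathcal H_i$ by $B_i'\psi_i=B_i\psi_i$ and $B_i'u=|0\rangle\otimes u$ for $u\in\mathcal D_i$. The two images have different total photon numbers, so $B'=\bigotimes_iB_i'$ is an isometry.

On $\mathcal H_i$, the operator $B_i'^\dagger B_i$ fixes $\psi_i$ and multiplies a $k$-photon vector of $\mathcal D_i$ by $(1-s)^{k/2}$. Hence $\langle B'\chi,B\chi\rangle\ge(1-s)^{jr/2}$. The trace distance between these two pure states is therefore at most

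$$
\sqrt{1-(1-s)^{jr}}\le\sqrt{jrs}<0.071. \tag{6}
$$

*Step 2: decomposing the channel of one source.* We drop the index $i$ in this step. Write $(u_k)$ for the basis of $\mathcal D$, and $Q$ for the projection onto $\mathcal D$. With $b=(1-s)^{r_i}$, equation (4) gives

$$
B\psi=\sqrt b\,|0\rangle\otimes\psi+\sum_kw_k\otimes u_k,\qquad\sum_k\|w_k\|^2=1-b.
$$

Put $V=\sum_k|w_k\rangle\langle u_k|$ and $\sigma=b|0\rangle\langle0|+VV^\dagger$. The channel $\Lambda(\xi)=\operatorname{tr}_{\rm env}(B'\xi B'^\dagger)$ satisfies

$$
\Lambda(|\psi\rangle\langle\psi|)=\sigma,\qquad\Lambda(|\psi\rangle\langle u_k|)=|w_k\rangle\langle0|,\qquad\Lambda(|u_k\rangle\langle u_l|)=\delta_{kl}|0\rangle\langle0|.
$$

Set $J=\sqrt b\,|0\rangle\langle\psi|+V/\sqrt b$, and define the completely positive maps

$$
\begin{aligned}
\mathcal C(\xi)&=J\xi J^\dagger+\langle\psi,\xi\psi\rangle VV^\dagger,\\
\mathcal R(\xi)&=\operatorname{tr}(Q\xi)\,\sigma,\\
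\mathcal A(\xi)&=\mathcal C(\xi)+\mathcal R(\xi)+(1-b)\operatorname{tr}(Q\xi)\,|0\rangle\langle0|,\\
\mathcal E(\xi)&=\operatorname{tr}(Q\xi)\,VV^\dagger+b^{-1}V\xi V^\dagger.
\end{aligned}
$$

Let $\Theta$ be transposition in the chosen basis. Evaluating both sides on matrix units shows that

$$
\Lambda\circ\Theta=\mathcal A-\mathcal E. \tag{7}
$$

Moreover, $\operatorname{tr}\mathcal E(\xi)=\operatorname{tr}(H\xi)$ with $H=(1-b)Q+b^{-1}V^\dagger V$. Since $\|V\|^2\le 1-b$ and $(1-b)/b\le rs/(1-rs)\le1/(199d)$, we have $0\le H\le\frac2{199d}Q$. Because $\Lambda\circ\Theta$ preserves the trace,

$$
\operatorname{tr}(\mathcal A+\mathcal E)(\xi)=\operatorname{tr}\big((1+2H)\xi\big). \tag{8}
$$

*Step 3: taking the product over sources.* Let $\bar\chi\in\mathcal M_j$ be the complex conjugate of $\chi$ in the product basis, and put $\xi=|\bar\chi\rangle\langle\bar\chi|$. We claim that

$$
\Big(\bigotimes_i\mathcal A_i\Big)(\xi)\ge\bigotimes_i\sigma_i. \tag{9}
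$$

By complete positivity, the left side dominates

$$
\sum_R\Big(\bigotimes_{i\in R}\mathcal R_i\otimes\bigotimes_{i\notin R}\mathcal C_i\Big)(\xi),
$$

where $R$ ranges over all sets of sources. Expand each $\mathcal R_i$ in the basis of $\mathcal D_i$. This produces one positive term for each set $R$ and each choice of basis vectors $(u_{k_i})_{i\in R}$. Keep only the choices in which these vectors together lack exactly $j$ photons.

The retained choices correspond bijectively to the product basis vectors $e$ of $\mathcal M_j$. For such a choice, the partial inner product of $\bar\chi$ with $\bigotimes_{i\in R}u_{k_i}$ has no missing photons, so it equals $\langle e,\bar\chi\rangle\bigotimes_{i\notin R}\psi_i$. Since $\mathcal C_i(|\psi_i\rangle\langle\psi_i|)=\sigma_i$, the corresponding term is $|\langle e,\bar\chi\rangle|^2\bigotimes_i\sigma_i$. Summing over $e$ proves (9).

Now let

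$$
Z=\Big(\bigotimes_i(\mathcal A_i+\mathcal E_i)\Big)(\xi)-\Big(\bigotimes_i\mathcal A_i\Big)(\xi)\ge0.
$$

By (7) and (9), the state of the first factor of $B'\chi$ is

$$
\Big(\bigotimes_i(\mathcal A_i-\mathcal E_i)\Big)(\xi)\ \ge\ \Big(\bigotimes_i\mathcal A_i\Big)(\xi)-Z\ \ge\ \bigotimes_i\sigma_i-Z.
$$

Here $\bigotimes_i\sigma_i$ is the state of the first factor of $B\psi$. The laws of the counts in these two states are thus within total variation distance $\operatorname{tr}Z$. At most $j$ sources are deficient in each component of $\bar\chi$, so (8) and (9) give

$$
\operatorname{tr}Z\le\Big(1+\frac4{199d}\Big)^j-1\le e^{4/199}-1<0.021.
$$

Adding (6) proves the lemma. ∎

*Proof of Proposition 3.1.* Fix $\alpha$ with $j=|\alpha|\le d$ and $\rho(\alpha)>0$. Put $\chi=\hat c^{\,\alpha}\psi/\|\hat c^{\,\alpha}\psi\|$, which lies in $\mathcal M_j$. The identity

$$
(\hat c^{\,\alpha})^\dagger g(\hat N)\,\hat c^{\,\alpha}=\alpha!\binom{\hat N}\alpha g(\hat N-\alpha)
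$$

shows that the law of $\hat N$ in the state $\chi$ is the Palm distribution at $\alpha$. By (5), its $s$-thinning is $p_\chi$.

We may assume that $\varphi$ has mean $0$ and variance $1$ under $p_\chi$, since the case of zero variance is immediate. Set

$$
\Phi=(\varphi(\hat N)\otimes1)B\chi,\qquad v=B^\dagger\Phi=(K_s\varphi)(\hat N)\chi.
$$

Then $\|\Phi\|=1$, $v\perp\chi$, and $v$ has $n-j$ photons. Also $\|v\|^2=\operatorname{Var}_\alpha(K_s\varphi(Y))$. We bound $(1-P)v$ and $Pv$ separately.

*The component $(1-P)v$.* By (4), $(1\otimes P_i)B_iu=B_iu$ for $u\in\mathcal H_i$. Hence $F_i=B_i^\dagger(1\otimes P_i)B_i$ is a positive contraction equal to the identity on $\mathcal H_i$. It preserves $\mathcal H_i^\perp$, and it conserves photon number because $P_i$ does.

Let $u\in\mathcal H_i^\perp$ be a unit vector with $k$ photons, so that $k\ge r_i$.

- If $k=r_i$, then $1\otimes P_i$ annihilates the term $\beta=0$ in (4). Thus $\langle u,F_iu\rangle\le1-(1-s)^{r_i}\le rs$.
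- If $k>r_i$, then $\langle u,F_iu\rangle$ is at most the probability that no more than $r_i$ of the $k$ photons enter the environment. This requires a success among the first $r_i+1$ binomial trials, so the probability is at most $(r+1)s$.

It follows that $\bigotimes_iF_i$ has norm at most $(r+1)s$ on the range of $1-P$. The operator $\varphi(\hat N)\otimes1$ does not act on the environment, so $(1\otimes P)\Phi=\Phi$. For every unit vector $u$ in the range of $1-P$,

$$
|\langle u,v\rangle|^2=|\langle(1\otimes P)Bu,\Phi\rangle|^2\le(r+1)s.
$$

Therefore $\|(1-P)v\|^2\le(r+1)s\le1/100$.

*The component $Pv$.* Suppose $Pv\ne0$, and put $\omega=Pv/\|Pv\|$. Then $\omega\in\mathcal M_j$ and $\omega\perp\chi$. Let $\Pi_x$ project onto the outcome $x$ of $\hat N\otimes1$, and put $\kappa(x)=\operatorname{Re}\langle B\omega,\Pi_xB\chi\rangle$. We have

$$
\|Pv\|=\langle B\omega,\Phi\rangle=\sum_x\varphi(x)\kappa(x),\qquad\kappa^2\le p_\chi p_\omega.
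$$

In particular, $\kappa$ vanishes wherever $p_\chi$ does. Elsewhere,

$$
\kappa^2/p_\chi\le|\kappa|+(p_\omega-p_\chi)_+.
$$

This is clear when $|\kappa|\le p_\chi$. In the other case it follows from $\kappa^2/p_\chi\le p_\omega=p_\chi+(p_\omega-p_\chi)$.

The unit vectors $\chi_\pm=(\chi\pm\omega)/\sqrt2$ lie in $\mathcal M_j$, and $p_{\chi_+}-p_{\chi_-}=2\kappa$. By Cauchy–Schwarz and Lemma 3.1,

$$
\|Pv\|^2\le\sum_{x:\,p_\chi(x)>0}\frac{\kappa(x)^2}{p_\chi(x)}\le d_{\rm TV}(p_{\chi_+},p_{\chi_-})+d_{\rm TV}(p_\omega,p_\chi)\le\frac25.
$$

Altogether, $\|v\|^2\le2/5+1/100<1/2$. ∎

#### 3.2.1 Example

Send $n$ single photons in pairs through $n/2$ balanced beam splitters. By the Hong–Ou–Mandel effect, each pair of outputs carries $(2,0)$ or $(0,2)$ with equal probability. The pattern $(1,1)$ remains impossible after thinning. A thermal substitute produces this pattern with probability of order $\eta^2$ in each pair, so it fails once $n\eta^2\to\infty$.

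For one pair, $\lambda_t(1\mid x)$ equals $1$ at $(0,0)$ and $(1,0)$, and vanishes at $(0,1)$, $(2,0)$ and $(0,2)$. On the support, therefore,

$$
\lambda_t(1\mid x)=1-x_2-\binom{x_1}2+\binom{x_2}2.
$$

A quadratic polynomial captures the interference exactly, including its zeros.

The dependence of $s$ on $r$ in Proposition 3.1 is necessary. Take the single source $(|r,0\rangle+|0,r\rangle)/\sqrt2$, the identity network, and $\varphi(x)=\operatorname{sign}(x_1-x_2)$. At $\alpha=0$, the ratio of the two variances in (M2) is $1-(1-s)^r$.

## 4 Simulation

Theorem 3.1 says that a good polynomial exists. We find it by least squares, using only binomial moments. Write $q_{t,y}(x)=\sum_{|\beta|\le d}z_\beta\binom x\beta$. This polynomial is a best approximation to $\lambda_t(y\mid\cdot)$ in $L^2$ of the law of $X_t$ exactly when

$$
\sum_{|\beta|\le d}z_\beta\,\mathbb E\Big[\binom{X_t}\alpha\binom{X_t}\beta\Big]=(1-t)\,t^{|\alpha|}(\alpha_y+1)\,\rho(\alpha+e_y)\qquad(|\alpha|\le d). \tag{10}
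$$

Indeed, the right side is $\mathbb E\big[(Y-X_t)_y\binom{X_t}\alpha\big]$. The matrix on the left is computed from the moments $t^{|\gamma|}\rho(\gamma)$ with $|\gamma|\le2d$, by applying in each coordinate the identity

$$
\binom xa\binom xb=\sum_{c=\max(a,b)}^{a+b}\binom ca\binom a{a+b-c}\binom xc.
$$

The system (10) may be singular. As a system of normal equations it is consistent, and any solution will do.

---

**Algorithm 1.** Sampling a Thinned Point Process from Its Moments

1. **Input:** $\eta\le1/2$, integers $d\ge1$ and $M\ge mn$, and the moments $\rho(\gamma)$ for $|\gamma|\le2d$.
2. Set $x=0$.
3. **For** $i=0,\dots,M-1$:
   - Set $t_i=i\eta/M$ and $h_i=\eta/(M(1-t_i))$.
   - For each $y$, solve (10) at $t=t_i$, and let $\tilde\lambda_i(y\mid x)$ be $q_{t_i,y}(x)$ clipped to $[0,n]$.
   - Add at most one point to $x$, choosing $y$ with probability $h_i\tilde\lambda_i(y\mid x)$.
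4. **Return** $x$.

---

Since $h_i\le1/M$, the probabilities in each step sum to at most $1$.

**Theorem 4.1.** *Under (M1) and (M2), the total variation distance between the output of Algorithm 1 and $X_\eta$ is at most*

$$
n\sqrt m\,\Big(\frac{4(d+1)\eta}s\Big)^{(d+1)/2}+\frac{2n^2}M.
$$

*Proof.* Give the points of $Y$ independent uniform marks in $[0,1]$, and let $X_t$ consist of those with mark at most $t$. Put $t_M=\eta$. Let $\nu_i$ be the law of $X_{t_i}$, and let $T_i$ be the conditional law of $X_{t_{i+1}}$ given $X_{t_i}$. Let $\tilde T_i$ be the transition kernel of the algorithm.

We have $\nu_{i+1}=\nu_iT_i$, and Markov kernels contract total variation. The error is therefore at most

$$
\sum_{i=0}^{M-1}\mathbb E_{x\sim\nu_i}\,d_{\rm TV}\big(T_i(x,\cdot),\tilde T_i(x,\cdot)\big). \tag{11}
$$

Note that each expectation is under the true law.

Given $Y$ and $X_{t_i}=x$, each remaining point arrives in the next step independently with probability $h_i$. Thus, given $x$ alone, the expected number of arrivals at $y$ is $h_i\lambda_{t_i}(y\mid x)$. Let $k$ be the total number of arrivals, and put $\pi_y=T_i(x,x+e_y)$. Then

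$$
\sum_y\big|h_i\lambda_{t_i}(y\mid x)-\pi_y\big|=\mathbb E[k\mathbf 1_{k\ge2}\mid x]\le\mathbb E[k(k-1)\mid x]\le n^2h_i^2.
$$

Likewise $\mathbb P(k\ge2\mid x)\le n^2h_i^2$. Summing the discrepancies over all outcomes other than $x$ gives

$$
d_{\rm TV}\big(T_i(x,\cdot),\tilde T_i(x,\cdot)\big)\le h_i\sum_y\big|\tilde\lambda_i(y\mid x)-\lambda_{t_i}(y\mid x)\big|+2n^2h_i^2.
$$

Apply Theorem 3.1 with $G(Y)=Y_y$. Since $x_y\in\mathcal P_d$ and clipping cannot increase the error,

$$
\mathbb E_{x\sim\nu_i}\big|\tilde\lambda_i(y\mid x)-\lambda_{t_i}(y\mid x)\big|\le\Big(\frac{4(d+1)\eta}s\Big)^{(d+1)/2}\sqrt{\operatorname{Var}Y_y}.
$$

Finally, $\sum_y\sqrt{\operatorname{Var}Y_y}\le(m\sum_y\mathbb EY_y^2)^{1/2}\le n\sqrt m$. Substituting these bounds and $h_i\le1/M$ into (11) proves the theorem. ∎

### 4.1 Lossy Optical Networks

**Theorem 4.2 (Simulation of Every Lossy Network).** *Consider an $n$-photon input of order $r$ and any network $A$ with $m$ outputs and transmission at most $\eta>0$. Let $0<\varepsilon<1$, and suppose an integer $d\ge1$ satisfies*

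$$
\big(1600\,r\,d^2\eta\big)^d\le\frac{\varepsilon^2}{4mn^2}. \tag{12}
$$

*Then a classical algorithm samples $\mu_A$ within total variation distance $\varepsilon$ in time $L^{O(d)}\operatorname{poly}(1/\varepsilon)$. In particular, (12) holds whenever*

$$
d=\Big\lceil\log_2\frac{4mn^2}{\varepsilon^2}\Big\rceil\qquad\text{and}\qquad\eta\le\frac1{3200\,r\,d^2}.
$$

*Proof.* Let $Y\sim\mu_{A/\sqrt\eta}$, so that $X_\eta\sim\mu_A$. Proposition 3.1 gives (M2) with $s=1/(200rd)$. By (12),

$$
4(d+1)\eta/s\le1600\,rd^2\eta<1.
$$

Run Algorithm 1 with $M=\lceil8mn^2/\varepsilon\rceil$. Theorem 4.1 bounds its error by $\varepsilon/2+\varepsilon/4$. Rounding the transition probabilities down to $O(\log(mM/\varepsilon))$ binary digits adds at most $\varepsilon/4$.

It remains to bound the running time. The moment $\rho(\gamma)$ is $\eta^{-|\gamma|}$ times the right side of (1) at $\alpha=\gamma$. For $|\gamma|\le2d$, that expression expands into at most $N^{4d}$ terms. Each term is a product of entries of $A$, their conjugates, and expectations of normally ordered monomials in at most $4d$ individual sources. These expectations lie in $\mathbb Q[\mathrm i]$ and are computed directly from the given polynomials.

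Hence all the required moments can be computed exactly in time $L^{O(d)}$. Each system (10) has at most $(m+1)^d$ unknowns and is solved by exact rational elimination. There are $mM$ such systems. ∎

**Corollary 4.1.** *Suppose $r$ is fixed, and $L$ and $1/\varepsilon$ are bounded by a fixed polynomial in $n$. There is a constant $c>0$ such that the following statements hold for every network.*

1. *If $\eta\le c/\log^2n$, the simulation takes time $n^{O(\log n)}$.*
2. *If $\eta\le1/\log^3n$, it takes time $n^{O(1+\log n/\log(1/\eta))}$. This is polynomial when $\eta\le n^{-\delta}$ for a fixed $\delta>0$.*
3. *If the network consists of $\ell$ layers, each of transmission at most a fixed $\tau<1$, then time $n^{O(\log n)}$ suffices once $\ell\ge(2\log\log n+O(1))/\log(1/\tau)$.*

*Proof.* Statement 1 is the last assertion of Theorem 4.2. For statement 2, take $d=\lceil C\log n/\log(1/\eta)\rceil$. For large $n$ we have $1600rd^2\eta\le\eta^{1/4}$, so (12) holds when the constant $C$ is large enough. Statement 3 follows from statement 1 and $\|A\|^2\le\tau^\ell$. ∎

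The theorem also covers three common variants.

- If the sources are explicit mixtures of states of definite photon number, first draw one component for each source.
- For partially distinguishable photons, include the internal degrees of freedom among the modes, and sum the resulting counts over them.
- If exactly $k$ photons survive a lossless network, as in [2, 20], simulate $\eta=k/n$ and reject unless $|X_\eta|=k$. This event has probability at least $1/(n+1)$, so it suffices to apply the theorem with accuracy of order $\varepsilon/n$.

## 5 Discussion and Conclusions

The square-root law reflects a limitation of earlier simulation methods. Every network with transmission at most $c/\log^2n$ admits a quasi-polynomial sampler, with no assumption of randomness, flatness, sparsity or detector noise. For arbitrary architectures with fixed loss per layer, this holds from depth $O(\log\log n)$ onward. The guarantee is asymptotic, and we have not optimized its constants.

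Three questions remain. The first is the case of constant transmission. Our proof loses one factor of $d$ in Proposition 3.1 and another in Theorem 3.1. For fixed $r$ and small constant $\eta$, it approximates the posterior intensities only to within $\exp(-\Omega(\eta^{-1/2}))$ times the standard deviations of the $Y_y$, which does not control total variation as $n$ grows. The second is whether polynomial time is possible at inverse-polylogarithmic transmission. The third is whether (M2) holds for sources in a coherent superposition of different photon numbers, since our verification uses that each source has a definite photon number.

## Appendix A – Proof of Theorem 3.1

Put $\delta=(d+1)t/s$. If $t=0$, the left side of (3) is zero. If $\delta\ge1/4$, the constant polynomial $q=\mathbb EG(Y)$ suffices. We therefore assume $0<\delta<1/4$, which implies $t<s$.

All level weights below are taken at the parameter $t$. Define the discounted tails

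$$
S_j(f)=\sum_{l>j}\delta^{l-j}W_l(f),\qquad\text{so that}\qquad S_{j-1}(f)=\delta\big(W_j(f)+S_j(f)\big). \tag{13}
$$

The plan is to show that a function orthogonal to $\mathcal P_d$ has exponentially small weight at level $0$, and then to conclude by duality. Steps 2 and 3 use the classical device of subtracting a polynomial so that all mean derivatives vanish, and then iterating a Poincaré inequality. See [3] for a related use in probability.

**Step 1: a Poincaré inequality with damped levels.** Fix $|\alpha|\le d$ with $\rho(\alpha)>0$. By the law of total variance, (M2) says that

$$
\operatorname{Var}_\alpha(K_s\varphi(Y))\le\mathbb E_\alpha\operatorname{Var}(\varphi(X_s)\mid Y).
$$

Take $\varphi=K_{t/s}h$, and expand the right side by Theorem 2.1 for the Palm distribution at parameter $s$. Using (2) and $s(1-s)(t/s)^2\le(t/s)\,t(1-t)$, we obtain for every function $h$

$$
\operatorname{Var}_\alpha(K_th(Y))\le\sum_{\beta\ne0}\Big(\frac ts\Big)^{|\beta|}\big(t(1-t)\big)^{|\beta|}\,\mathbb E_\alpha\Big[\binom Y\beta\big(K_tD^\beta h(Y-\beta)\big)^2\Big]. \tag{14}
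$$

**Step 2: functions with vanishing mean derivatives.** For $\rho(\alpha)>0$, put $c_\alpha(g)=\mathbb E_\alpha[K_tD^\alpha g(Y)]$. Let $j\le d$, and suppose that $c_\alpha(g)=0$ whenever $|\alpha|=j$ and $\rho(\alpha)>0$. Then

$$
W_j(g)=\big(t(1-t)\big)^j\sum_{|\alpha|=j,\ \rho(\alpha)>0}\rho(\alpha)\operatorname{Var}_\alpha\big(K_tD^\alpha g(Y)\big).
$$

Apply (14) with $h=D^\alpha g$, and collect terms according to $\gamma=\alpha+\beta$. The identities

$$
\binom Y\alpha\binom{Y-\alpha}\beta=\binom\gamma\alpha\binom Y\gamma,\qquad\sum_{|\alpha|=j}\binom\gamma\alpha=\binom{|\gamma|}j
$$

give

$$
W_j(g)\le\sum_{l>j}\binom lj\Big(\frac ts\Big)^{l-j}W_l(g)\le S_j(g). \tag{15}
$$

The last inequality uses $\binom lj\le(j+1)^{l-j}\le(d+1)^{l-j}$.

**Step 3: subtracting a polynomial.** Fix any function $f$ and any $k\le d$. For $|\beta|\le|\alpha|$, the function $D^\alpha\binom x\beta$ is identically $1$ if $\beta=\alpha$, and identically $0$ otherwise. The equations

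$$
c_\alpha(q)=c_\alpha(f)\qquad(|\alpha|\le k,\ \rho(\alpha)>0)
$$

are therefore triangular in the coefficients of $q\in\mathcal P_k$. Solve them from degree $k$ downward, giving coefficient zero to those $\binom x\beta$ with $\rho(\beta)=0$.

Put $g=f-q$. Then (15) holds for all $j\le k$, and (13) gives $S_{j-1}(g)\le2\delta S_j(g)$ for $1\le j\le k$. Differences of $q$ of order greater than $k$ vanish, so $S_k(g)=S_k(f)$. Hence

$$
\sum_{j\le k}W_j(g)\le\sum_{j\le k}(2\delta)^{k-j}S_k(f)\le2S_k(f). \tag{16}
$$

**Step 4: functions orthogonal to polynomials.** Suppose now that $f$ is orthogonal to $\mathcal P_d$ in $L^2$ of the law of $X_t$. Fix $k\le d$, and take $q$ and $g$ from Step 3. The polynomial $q$ has no levels above $k$, so Theorem 2.1 gives

$$
\sum_{j\le k}\langle f,q\rangle_j=\mathbb E[f(X_t)q(X_t)]=0.
$$

Combining this with (16),

$$
W_k(f)\le\sum_{j\le k}\big(W_j(f)+W_j(q)\big)=\sum_{j\le k}W_j(g)\le2S_k(f).
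$$

This holds for every $k\le d$. By (13), it follows that $S_{k-1}(f)\le3\delta S_k(f)$ for $1\le k\le d$. Also $S_d(f)\le\delta\,\mathbb E[f(X_t)^2]$, by Theorem 2.1. Consequently,

$$
W_0(f)\le2S_0(f)\le2(3\delta)^d\,\delta\,\mathbb E[f(X_t)^2]\le(4\delta)^{d+1}\,\mathbb E[f(X_t)^2]. \tag{17}
$$

**Step 5: duality.** Let $q^*\in\mathcal P_d$ attain the minimum in (3). Define $f(x)=\mathbb E[G(Y)\mid X_t=x]-q^*(x)$ on the support of $X_t$, and extend $f$ by zero elsewhere. Then $f$ is orthogonal to $\mathcal P_d$, and in particular to $q^*$ and to the constants. Therefore

$$
\mathbb E[f(X_t)^2]=\mathbb E\big[f(X_t)\,(G(Y)-\mathbb EG(Y))\big]=\mathbb E\big[K_tf(Y)\,(G(Y)-\mathbb EG(Y))\big]\le\sqrt{W_0(f)\operatorname{Var}G(Y)}.
$$

Inserting (17) yields $\mathbb E[f(X_t)^2]\le(4\delta)^{d+1}\operatorname{Var}G(Y)$, which is (3). ∎

## References

[1] S. Aaronson and A. Arkhipov, *The computational complexity of linear optics*, Theory Comput., 9 (2013), pp. 143–252.

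[2] S. Aaronson and D. J. Brod, *BosonSampling with lost photons*, Phys. Rev. A, 93 (2016), 012335.

[3] R. Adamczak and P. Wolff, *Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order*, Probab. Theory Related Fields, 162 (2015), pp. 531–586.

[4] V. L. Alev and L. C. Lau, *Improved analysis of higher order random walks and applications*, in Proc. STOC, 2020.

[5] A. Angrisani and H. Mhiri, *Polynomial-time classical simulation of boson and fermion sampling under thermal loss*, arXiv:2611.08444, 2026.

[6] D. J. Brod and M. Oszmaniec, *Classical simulation of linear optics subject to nonuniform losses*, Quantum, 4 (2020), 267.

[7] G. Chandrasekaran, J. Gaitonde, A. Moitra, and A. Vasilyan, *Low-degree learning from localization schemes*, arXiv:2604.06109, 2026.

[8] Y. Chen and R. Eldan, *Localization schemes: a framework for proving mixing bounds for Markov chains*, in Proc. FOCS, 2022.

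[9] P. Clifford and R. Clifford, *The classical complexity of boson sampling*, in Proc. SODA, 2018.

[10] D. J. Daley and D. Vere-Jones, *An Introduction to the Theory of Point Processes*, vols. I and II, 2nd ed., Springer, 2003 and 2008.

[11] Y. Dikstein, I. Dinur, Y. Filmus, and P. Harsha, *Boolean function analysis on high-dimensional expanders*, in Proc. RANDOM, 2018.

[12] A. El Alaoui, A. Montanari, and M. Sellke, *Sampling from the Sherrington–Kirkpatrick Gibbs measure via algorithmic stochastic localization*, in Proc. FOCS, 2022.

[13] R. García-Patrón, J. J. Renema, and V. Shchesnovich, *Simulating boson sampling in lossy architectures*, Quantum, 3 (2019), 169.

[14] B. Go and H. Jeong, *Polynomial-time classical simulation of BosonSampling under any constant-fraction photon loss*, arXiv:2610.27065, 2026.

[15] G. Kalai and G. Kindler, *Gaussian noise sensitivity and BosonSampling*, arXiv:1409.3093, 2014.

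[16] Y. Lim, *Boson sampling is fragile to loss*, arXiv:2611.01434, 2026.

[17] Y. Lim, *Classical simulation of lossy Gaussian boson sampling beyond square-root regime*, arXiv:2610.06526, 2026.

[18] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.

[19] C. Oh, *Classical simulability of constant-depth linear-optical circuits with noise*, npj Quantum Inf., 11 (2025), 126.

[20] M. Oszmaniec and D. J. Brod, *Classical simulation of photonic linear optics with lost particles*, New J. Phys., 20 (2018), 092002.

[21] S. Park and C. Oh, *Matrix product state approach to lossy boson sampling and noisy IQP sampling*, arXiv:2510.24137, 2025.

[22] S. Rahimi-Keshari, T. C. Ralph, and C. M. Caves, *Sufficient conditions for efficient classical simulation of quantum optics*, Phys. Rev. X, 6 (2016), 021039.

[23] J. Renema, V. Shchesnovich, and R. García-Patrón, *Classical simulability of noisy boson sampling*, arXiv:1809.01953, 2018.
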